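\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\def\G{\Gamma}
\def\e{\epsilon}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\fa{\mathfrak a}
\def\SL{\mathrm{SL}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\modsym}[2]{\left\langle #1,#2\right\rangle}

\begin{document}
\title{Hecke orbits and modular symbols of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

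\begin{abstract}
We fix a cusp form for a non-uniform congruence lattice of arbitrary rank. We prove that its normalized periods over the modular symbols in a single Hecke orbit have a Gaussian limiting distribution. The variance is proportional to the volume of a polytope attached to the orbit. For harmonic forms on congruence quotients of $\SL_3(\R)/\mathrm{SO}(3)$ we evaluate it in closed form.
\end{abstract}
\maketitle

\section{Introduction}
Let $\omega$ be a real cuspidal harmonic $1$-form on a hyperbolic surface $Y$ of finite area. Petridis and Risager showed that its periods, the modular symbols, are asymptotically Gaussian, with variance $2\norm{\omega}^2/\vol(Y)$ per unit of length. They did so for paths between cusps \cite{PR1,PR3} and, on compact surfaces, for the ordering given by hyperbolic lattice-point counting \cite{PR2}. Their results were extended to hyperbolic $3$-space by Constantinescu \cite{Co}, and to general automorphic forms on Fuchsian groups by Bettin, Drappeau and Lee \cite{BDL}. These works average over all symbols up to a given size. Mazur and Rubin \cite{MR} conjectured that for $\G_0(N)$ the symbols with one fixed large denominator are already Gaussian. This was recently proved by Kim and Lee \cite{KL}.

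In higher rank the geodesics between cusps are replaced by flats. For $\SL_n$ these are the modular symbols of Ash and Rudolph \cite{AR}. Their periods do not define characters of the lattice, so the perturbation method of \cite{PR1,PR2} does not apply. David and Shapira \cite{DS} proved equidistribution theorems for such flats in the space of lattices. Bj\"orklund, Fregoli and Gorodnik \cite{BFG2} proved central limit theorems for higher rank diagonal actions with a Lebesgue-random starting point. We know of no limit law in the literature for modular symbols of higher rank.

In this paper we prove such a law for every non-uniform congruence lattice, and we do so in the strong form of Mazur and Rubin, \emph{with the denominator fixed}. We begin with $\SL_3$.

Let $\mathcal S$ be the space of positive definite $3\times3$ matrices $Z$ of determinant $1$, with the metric $\frac12\operatorname{tr}\big((Z^{-1}dZ)^2\big)$. Let $\G\subset\SL_3(\Z)$ be a congruence subgroup and $Y=\G\backslash\mathcal S$. An integer matrix $x$ of positive determinant, rescaled to determinant $1$, defines the flat
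$$(t_1,t_2)\mapsto x\,\diag(e^{2t_1},e^{2t_2},e^{-2t_1-2t_2})\,x^T .$$
We write $\modsym{x}{\omega}$ for the integral of a cuspidal $2$-form $\omega$ over this flat. Let $M(q_1,q_2)$ be the set of such matrices with elementary divisors $1,q_1,q_1q_2$.

\begin{theorem}\label{sl3}
Let $\omega\ne0$ be a real cuspidal harmonic $2$-form on $Y$, and put
$$\mathcal V=\frac{3\norm{\omega}^2}{\vol(Y)}\left(\log^2q_1+4\log q_1\log q_2+\log^2q_2\right).$$
Then
$$\frac{\#\{x\in\G\backslash M(q_1,q_2)\mid \modsym{x}{\omega}/\sqrt{\mathcal V}\in[a,b]\}}{\#\,\G\backslash M(q_1,q_2)}\longrightarrow\frac1{\sqrt{2\pi}}\int_a^be^{-t^2/2}\,dt$$
as $q_1q_2\to\infty$.
\end{theorem}

For squarefree $q$ the set $M(1,q)$ consists of all matrices of determinant $q$. So a typical symbol of determinant $q$ has size $\log q$, compared with $\sqrt{\log q}$ in rank one. Examples of forms $\omega$ are given in \cite{AGG}.

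For the general result, let $\mathbf G$ be a simply connected, almost $\Q$-simple group of $\Q$-rank $r\ge1$. Let $G=\mathbf G(\R)$, let $\G\subset\mathbf G(\Q)$ be a congruence subgroup, and give $X=\G\backslash G$ its invariant probability measure. Let $\fa$ be the Lie algebra of a maximal $\Q$-split torus, with a Lebesgue measure $dt$ and Weyl group $W$. By a \emph{cusp form} we mean a real smooth function $\phi$ on $X$ which decreases rapidly together with all its derivatives, and whose constant terms along proper rational parabolic subgroups vanish. For $x\in G$ with $\Ad x$ rational we define the modular symbol
$$\modsym{x}{\phi}=\int_\fa\phi(xe^t)\,dt .$$
We let $x$ run through one Hecke orbit $\Omega=\G\backslash\G g\G$, where $\Ad g$ is rational, and write $\E$ for the mean over this finite set.

The size of $g$ is measured by a polytope. Let $\mathfrak u_1,\dots,\mathfrak u_r$ be the nilradicals of the standard maximal rational parabolic subalgebras. Let $\chi_i$ be the weight of $\fa$ on the line $\bigwedge^{\dim\mathfrak u_i}\mathfrak u_i\subset\bigwedge\mathfrak g$, and let $V_i$ be the representation generated by this line. Fix a $\G$-stable lattice $V_i(\Z)$, and let $d_i=d_i(g)$ be the least positive integer with $d_igV_i(\Z)\subset V_i(\Z)$. We set
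$$L=\log(d_1\cdots d_r),\qquad \Pi=\{t\in\fa\mid\chi_i(wt)\le\log d_i\text{ for all $i$ and all }w\in W\}.$$

\begin{theorem}\label{main}
Let $\phi$ be a cusp form and
$$\sigma^2=\int_\fa\int_X\phi(xe^t)\phi(x)\,dx\,dt .$$
Let $x$ be uniformly distributed on $\Omega$. As $L\to\infty$, the distribution of $\modsym{x}{\phi}/\sqrt{\vol(\Pi)}$ tends to the Gaussian distribution with mean $0$ and variance $\sigma^2$, and its second moment tends to $\sigma^2$.
\end{theorem}

If $\sigma=0$ the limit is the point mass at $0$. Nothing is assumed about the prime factors of the $d_i$. For $r=1$ the theorem gives an analogue of \cite{KL} for Bianchi groups and for non-compact congruence hyperbolic manifolds of any dimension.

The main step is to show that distant points of a random modular symbol are independent. Let $S(F)$ be the sum of the sup norms of the derivatives of $F$ up to a fixed large order. For $\e>0$ let $\Pi_\e$ be the set of $t$ with
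$$\chi_i(wt)\le\log d_i-\e L\ \text{ for all }i,w,\qquad\abs{\alpha(t)}\ge\e L\ \text{ for all roots }\alpha .$$

\begin{theorem}\label{mixing}
For $k\ge1$ and $\e>0$ there is $\delta>0$ such that, for $t_1,\dots,t_k\in\Pi_\e$ and smooth functions $F_1,\dots,F_k$ on $X$,
$$\E\prod_{j=1}^kF_j(xe^{t_j})=\prod_{j=1}^k\int_XF_j+O\Big(e^{-\delta\Delta}\prod_{j=1}^kS(F_j)\Big),$$
where $\Delta$ is the minimum of $L$ and the distances $\abs{t_i-t_j}$, $i\ne j$.
\end{theorem}

For points in one Weyl chamber we adapt the induction of Bj\"orklund, Einsiedler and Gorodnik \cite{BEG}. Points on opposite sides of a wall are separated by expansion in $\SL_2(\Z/n\Z)$, acting through the root of that wall. In rank one this use of the Bourgain--Gamburd method \cite{BoG1} goes back to Shkredov \cite{Sh} and is the basis of \cite{KL}. We need it for arbitrary $n$, and here we rely on the recent preprints of Zhang \cite{Zh} and of Kim and Lee, see Lemma \ref{expansion}. The contribution of the complement of $\Pi_\e$ is bounded in Section \ref{sechoro}, where cuspidality is used.

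\section{Hecke orbits}\label{sechecke}
Throughout, $L$ is large. The positive constants $\delta$ and $C$ may change from line to line. They, and all implied constants, are independent of $g$. We have
\begin{equation}\label{sobolev}
S(F_1F_2)\ll S(F_1)S(F_2),\qquad S(F(\cdot\,h))\ll\norm{h}^CS(F).
\end{equation}
By property $(\tau)$, see \cite{BS,Cl} and \cite[\S6]{EMV},
\begin{equation}\label{decay}
\int_XF_1(xh)F_2(x)\,dx=\int_XF_1\int_XF_2+O\big(\norm{h}^{-\delta}S(F_1)S(F_2)\big),
\end{equation}
uniformly over all congruence subgroups of $\mathbf G(\Q)$.

For each pair of roots $\pm\alpha$ the Jacobson--Morozov theorem gives a $\Q$-homomorphism $\iota_\alpha:\SL_2\to\mathbf G$ which maps the upper and lower unipotent matrices $n^\pm(s)$ to one-parameter subgroups $u_{\pm\alpha}(s)$ of $\exp\mathfrak g_{\pm\alpha}$. We fix $N$ such that every $\iota_\alpha$ maps the principal congruence subgroup of level $N$ into $\G$. Then right multiplication by $u_\alpha(N\Z)$ permutes $\Omega$, and
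\begin{equation}\label{move}
x\,u_\alpha(s)\,e^t=xe^t\,u_\alpha(se^{-\alpha(t)}).
\end{equation}

Each $V_i$ is a faithful representation of the adjoint group. Hence the matrix entries of any rational representation of that group are polynomials in those of $V_i$. It follows that $\log d_i\asymp L$. So $\Pi$ lies between two balls about $0$ of radius $\asymp L$, and $\vol(\Pi)\asymp L^r$. We apply the same remark to $V_i^*$, and to conjugation on the algebra spanned by $\mathbf G(\Q)$ in a faithful representation. This gives an integer
$$D=e^{O(L)},$$
divisible by every $d_i(g)d_i(g^{-1})$, such that the principal congruence subgroup of level $D$ in $\SL_2(\Z)$ acts trivially on $\Omega$ through each $\iota_\alpha$.

A Weyl chamber determines simple roots $\alpha_i$, a minimal parabolic subgroup with Langlands decomposition $P=UAM$, $A=\exp\fa$, and primitive vectors $v_i\in V_i(\Z)$ spanning the lines $\bigwedge^{\dim\mathfrak u_i}\mathfrak u_i$, of weight $\chi_i$. The $V_i$, the $d_i$ and $\Pi$ do not depend on the chamber. We use this notation for whichever chamber is under discussion.

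\begin{lemma}\label{orbits}
There are a finite set $\Xi\subset\mathbf G(\Q)$ and a compact set $M_0\subset M$ such that every $x\in\Omega$ satisfies
$$xU=\G\xi Ue^{-\nu}m,\qquad\xi\in\Xi,\quad m\in M_0,\quad\nu\in\fa,$$
with $\chi_i(\nu)\le\log d_i+O(1)$ for all $i$. For fixed $\e>0$, the proportion of $x$ with $\chi_i(\nu)<\log d_i-\e L$ is $O(e^{-\delta L})$.
\end{lemma}

\begin{proof}
The group $xPx^{-1}$ is a minimal rational parabolic subgroup. There are finitely many of these up to $\G$-conjugacy, and arithmetic quotients of $UM$ are compact. Hence $x=\gamma\xi ue^{-\nu}m$ with $\gamma\in\G$, $u\in U$ and $\xi,m$ as stated. Then $xv_i=\pm e^{-\chi_i(\nu)}\gamma\xi v_i$. Let $c(x)$ be the greatest common divisor of the coordinates of the integral vector $d_ixv_i$. It divides $D$, and
$$\chi_i(\nu)=\log d_i-\log c(x)+O(1).$$
It remains to prove that $\E\,c(x)^\theta=e^{o(L)}$ for some fixed $\theta>0$.

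The group $\mathbf G$ is generated by rational one-parameter unipotent subgroups. A suitable product of them is a polynomial map $\tau(s_1,\dots,s_l)$ with Zariski dense image. After rescaling the variables, $\tau(\Z^l)\subset\G$ and $\tau(s)v_i$ has integral coefficients. These coefficients span a sublattice of finite index in $V_i(\Z)$.

Fix $x$ and a prime $p$. The matrix $d_ix$ is non-zero modulo $p$. So some coordinate of $d_ix\tau(s)v_i$ is a polynomial of bounded degree whose content has $p$-part dividing that index. Its zeros modulo $p^j$ have density $O(p^{-2\theta j})$, with $\theta>0$ and the implied constant independent of $x$, $p$ and $j$. By the Chinese remainder theorem the mean of $c(x\tau(s))^\theta$ over $s$ modulo $D$ is at most $\prod_{p\mid D}C=e^{o(L)}$. Since each $\tau(s)$ permutes $\Omega$, the lemma follows.
\end{proof}

We write $[U]$ for the compact quotient of $U$ by an arithmetic subgroup, with its probability measure. Let $\mathcal F$ be a bounded fundamental domain for $(\G\cap U)\backslash U$, of measure $1$, which contains a neighbourhood of the identity. The sum of $F(xv)$ over one $(\G\cap U)$-orbit of points $x$ is a function of $v\in(\G\cap U)\backslash U$. Integrating it over $\mathcal F$ therefore gives a $U$-invariant measure on $xU$. Thus
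\begin{equation}\label{smoothing}
\E\int_{\mathcal F}F(xv)\,dv=\E\int_{[U]}F(\xi ue^{-\nu}m)\,du .
\end{equation}
The functions $h\mapsto F(\xi hm)$ live on finitely many congruence quotients, and their norms are $\ll S(F)$. If $F$ is a cusp form, they form a bounded family of cusp forms.

\section{Closed horospheres}\label{sechoro}
Results of the following type are in \cite{MSG,DKL,Shi}. We include the argument to make the dependence on $F$ clear.

\begin{lemma}\label{horo}
If $\Delta=\min_i\chi_i(y)\ge0$, then
$$\int_{[U]}F(ue^{-y})\,du=\int_XF+O(e^{-\delta\Delta}S(F)).$$
\end{lemma}

\begin{proof}
Fix $\rho$ in the open chamber. Write $y=y'+s\rho$ with $s\asymp\Delta$ and $\chi_i(y')\ge0$ for all $i$. Let $B\subset U$ be a ball, in exponential coordinates, which contains $\mathcal F$. Let $w\ne0$ be an integral vector in $\bigwedge\mathfrak g$. Applying root vectors of $U$ to $w$ a bounded number of times, we reach a non-zero $U$-fixed vector $w'$ with bounded denominator. Its weights are dominant, hence non-negative on $y'$. As $w'$ is a derivative of the polynomial map $u\mapsto u^{-1}w$, we get
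$$\sup_{u\in B}\lVert e^{y'}u^{-1}w\rVert\gg\lVert e^{y'}w'\rVert\gg1 .$$
This is the hypothesis of the non-divergence theorem of Kleinbock and Margulis \cite[Theorem 5.2]{KM}. It shows that the lattice $\Ad(e^{y'}u^{-1})\mathfrak g(\Z)$ has a non-zero vector shorter than $\eta$ only for a set of $u\in B$ of measure $O(\eta^\delta)$. The injectivity radius is bounded below by a power of the length of the shortest vector. So it exceeds $C\eta$ at $z=\G ue^{-y'}$ outside a set of measure $O(\eta^\delta)$.

Let $f$ be a bump function on $U$ of mass $1$ and radius $\eta$. By $U$-invariance our integral is the mean over $z$ of $\int_Uf(v)F(zve^{-s\rho})\,dv$. At a point $z$ of large injectivity radius we thicken $f$ by $\eta$ along the opposite parabolic subgroup, which is not expanded by $b\mapsto e^{s\rho}be^{-s\rho}$. By \eqref{decay} the inner integral is then $\int_XF+O((\eta+\eta^{-C}e^{-\delta s})S(F))$. We take for $\eta$ a small power of $e^{-s}$.
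\end{proof}

In particular, cusp forms have mean zero. If some $\chi_i(y)$ is negative, then $(ue^{-y})^{-1}v_i=e^{\chi_i(y)}v_i$ is short and $ue^{-y}$ lies far out in the cusp. Rapid decay gives
\begin{equation}\label{cusp}
\phi(ue^{-y})\ll\exp\big(\min_i\chi_i(y)\big).
\end{equation}
The next estimate holds for all $y$ and $y'$, including those for which the horospheres do not equidistribute. For abelian horospherical subgroups of $\SL_n$, uniform estimates of this kind were found in \cite{BFG1}.

\begin{proposition}\label{twopoint}
Uniformly for $\phi$ in a bounded family of cusp forms,
$$\int_{[U]}\phi(ue^{-y})\phi(ue^{-y'})\,du\ll e^{-\delta\abs{y-y'}},\qquad y,y'\in\fa .$$
\end{proposition}

\begin{proof}
Put $\Delta=\abs{y-y'}$. The bases $(\alpha_i)$ and $(\chi_i)$ are dual up to positive factors, so $\abs{z}^2$ is a positive combination of the products $\alpha_i(z)\chi_i(z)$. After possibly interchanging $y$ and $y'$, there is an index $i$ with
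$$\alpha_i(y-y')\ge2c\Delta,\qquad\chi_i(y-y')\ge2c\Delta,$$
where $c>0$ is fixed. Let $B$ be a large constant. By \eqref{cusp} we may assume that all $\chi_j(y)$ and $\chi_j(y')$ are at least $-cB^{-r}\Delta$. Then $\chi_i(y)\ge c\Delta$.

Write $\alpha=\alpha_i$ and $\Theta(x)=R^{-1}\int_0^R\phi(xu_\alpha(s))\,ds$, where $R\ge1$. We translate $u$ by $u_\alpha(se^{-\alpha(y)})$ and average over $0\le s\le R$. By \eqref{move} our integral equals
$$\int_{[U]}\Theta(ue^{-y})\phi(ue^{-y'})\,du+O(Re^{-c\Delta}).$$
We shall prove that
\begin{equation}\label{theta}
\int_{[U]}\Theta(ue^{-y})^2\,du\ll R^{-\delta}+R^Ce^{-\delta\Delta}.
\end{equation}
The proposition then follows from the Cauchy--Schwarz inequality, with $R$ a small power of $e^\Delta$.

By the pigeonhole principle there is $\theta=cB^{-l}\Delta$, with $0\le l<r$, such that no $\chi_j(y)$ lies in $(\theta/B,\theta)$. Let $J$ be the connected component containing $i$ of the subset $\{j\mid\chi_j(y)\ge\theta\}$ of the Dynkin diagram. Let $G_J$ be the group generated by the root groups of $\pm\alpha_j$, $j\in J$. It is a factor of the derived group of a Levi subgroup, so it satisfies the same hypotheses as $G$. Let $V$ be the unipotent radical of the corresponding standard parabolic subgroup. Then $U=V\rtimes(U\cap G_J)$.

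Write $y=y_J+z$, where $y_J$ is in the span $\fa_J$ of the coroots $\alpha_j^\vee$, $j\in J$, and $z\perp\fa_J$. Then $e^z$ commutes with $G_J$. The coordinates of $y$ in the basis of simple coroots are positive multiples of the $\chi_j(y)$. For $k\notin J$, either $\alpha_k^\vee\perp\fa_J$, or $k$ is adjacent to $J$ and $\abs{\chi_k(y)}\le\theta/B$. So all coordinates of $y_J$ are $\gg\theta$ when $B$ is large. We apply Lemma \ref{horo} to the group $G_J$ and the function $h\mapsto\int_{[V]}\Theta(vhe^{-z})^2\,dv$, whose norm is $O(R^C)$. We get
\begin{equation}\label{levi}
\int_{[U]}\Theta(ue^{-y})^2\,du=\int_{X_J}\Theta(pe^{-z})^2\,dp+O(R^Ce^{-\delta\Delta}),
\end{equation}
where $X_J=(\G\cap V)(\G\cap G_J)\backslash VG_J$. Put $\psi(p)=\phi(pe^{-z})$ and
$$b(s)=\int_{X_J}\psi(pu_\alpha(s))\psi(p)\,dp .$$
For \eqref{theta} it suffices to show that $b(s)\ll(1+\abs s)^{-\delta}$, uniformly in $z$.

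Here we argue as Burger and Sarnak do in \cite{BS}. Let $a_n\in A$ act by $1$ on the simple root spaces in $J$ and by $1/n$ on the others. For sufficiently divisible $n$, the lattice $\Lambda_n=a_n(\G\cap V)a_n^{-1}$ contains $\G\cap V$ and is normalized by $\G\cap G_J$. The image of $\Lambda_nG_J$ in $X_J$ is a finite union of $G_J$-orbits, each a congruence quotient of $G_J$. These unions equidistribute in $X_J$ as $n\to\infty$, since $\Lambda_n$ has a fundamental domain which shrinks to a point. The derivatives of $\psi$ along $G_J$ are bounded independently of $z$. We apply \eqref{decay} on each orbit and let $n\to\infty$ along a subsequence. This gives
$$b(s)=b_\infty+O((1+\abs s)^{-\delta})$$
with $b_\infty$ independent of $s$. By the Howe--Moore theorem $b_\infty=\langle\psi,\psi_0\rangle$, where $\psi_0$ is the projection of $\psi$ to the $G_J$-invariant vectors of $L^2(X_J)$.

If $J$ is the whole diagram, then $\psi_0=0$ because $\phi$ has mean zero. Otherwise let $k\notin J$ be adjacent to $J$. By Mautner's lemma, $\psi_0$ is invariant under the subalgebra generated by the non-zero weight spaces of $\fa_J$ in $\mathrm{Lie}(VG_J)$. This subalgebra is an ideal and contains $\mathfrak g_{\alpha_k}$, so it contains $\mathfrak u_k$. The group $\exp\mathfrak u_k$ is normal in $VG_J$, and $\psi$ has mean zero along its orbits because $\phi$ is cuspidal. Hence $b_\infty=0$.
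\end{proof}

\begin{corollary}\label{variance}
The integral $\modsym x\phi$ converges absolutely, and for measurable $E\subset\fa$,
$$\E\abs{\int_E\phi(xe^t)\,dt}^2\ll\int_Ee^{-\delta\dist(t,\Pi)}\,dt .$$
\end{corollary}

\begin{proof}
We may assume that $E$ lies in one closed chamber. For $t$ in this chamber and $\lambda=\max_i(\chi_i(t)-\log d_i)\ge0$ we have $t\in(1+C\lambda/L)\Pi$, so $\dist(t,\Pi)\ll\lambda$. By Lemma \ref{orbits} and \eqref{cusp}, a cusp form is $O(e^{-\delta\dist(t,\Pi)})$ on $xUe^t$. This gives the convergence.

We apply the Sobolev inequality on $\mathcal F$ to $v\mapsto\int_E\phi(xve^t)\,dt$. It gives
$$\abs{\int_E\phi(xe^t)\,dt}^2\ll\sum_{\mathcal D}\int_{\mathcal F}\abs{\int_Ee^{-\beta_{\mathcal D}(t)}(\mathcal D\phi)(xve^t)\,dt}^2dv .$$
Here $\mathcal D$ runs over finitely many monomials in root vectors of $U$, and the weight $\beta_{\mathcal D}$ of $\mathcal D$ is non-negative on $E$. Each $\mathcal D\phi$ is a cusp form. We take the mean over $x$, use \eqref{smoothing} and expand the square. The correlation of the points $t$ and $t'$ is $O(e^{-\delta\abs{t-t'}})$ by Proposition \ref{twopoint}, and it is also $O(e^{-\delta\dist(t,\Pi)})$. We use the geometric mean of the two bounds and integrate over $t'$.
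\end{proof}

\section{Crossing the walls}\label{secwalls}
An irreducible representation of $\SL_2(\Z)$ has \emph{level} $n$ if it factors through $\SL_2(\Z/n\Z)$ and $n$ is minimal. For a unitary representation $\varrho$ we put
$$A_H^\pm=\frac1H\sum_{h=1}^H\varrho(n^\pm(Nh)).$$

\begin{lemma}\label{expansion}
For $\e>0$ there is $\delta>0$ such that, if $\varrho$ is irreducible of level $n$ and $H\ge n^\e$, then $\norm{(A_H^+)^*A_H^-}\ll n^{-\delta}$.
\end{lemma}

\begin{proof}
Let $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Let $\mu$ be the distribution of $n^+(-t)\,w\,n^+(s)$ modulo $n$, where $s$ and $t$ are uniform in intervals of at least $n^\e$ integers, and let $\tilde\mu$ be its image under inversion. Kim and Lee \cite[Proposition 3.1]{KL} deduce from the flattening theorem of Zhang \cite[Theorem 2.4]{Zh} that
$$\norm{(\tilde\mu*\mu)^{*k}}_{\ell^2(\SL_2(\Z/n\Z))}\le n^{-5/4}$$
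for some $k=k(\e)$ and all $n\ge n_0(\e)$. We take $1\le t,-s\le NH$. If $s$ and $t$ are restricted to multiples of $N$, we obtain a probability measure $\mu'\le N^2\mu$, and $\varrho(\mu')=(A_H^+)^*A_H^-\varrho(w)$. By the Plancherel formula,
$$\dim\varrho\cdot\norm{\varrho(\mu')}^{4k}\le n^3\norm{(\tilde\mu'*\mu')^{*k}}_2^2\ll n^{1/2}.$$
A representation of level $p^j$ has dimension $\gg p^j$, see \cite[Lemma 7.1]{BoG2}. So $\dim\varrho\gg n^{3/4}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixing}]
We may assume that the $F_j$ are real with $S(F_j)\le1$. We use induction on $k$.

Let $k=1$, and work with the chamber containing $t=t_1$. For $v\in\mathcal F$ the element $e^{-t}ve^t$ is within $O(e^{-\e L})$ of the identity. By \eqref{smoothing},
$$\E F_1(xe^t)=\E\int_{[U]}F_1(\xi ue^{-(\nu-t)}m)\,du+O(e^{-\e L}).$$
By Lemma \ref{orbits} we have $\chi_i(\nu-t)\ge\e L/2$ for all $i$, except for a proportion $O(e^{-\delta L})$ of the points $x$. Lemma \ref{horo} now gives the claim.

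Let $k\ge2$. By the inductive hypothesis we may assume that every $F_j$ has mean zero. For $I\subset\{1,\dots,k\}$ put $f_I(x)=\prod_{j\in I}F_j(xe^{t_j})$, and let $f$ be the full product. Let $R=e^{\theta\Delta}$, where $\theta>0$ is small in terms of $k$ and $\e$.

We first prove an auxiliary bound. Suppose that $I$ is non-empty and proper, and that $\alpha$ is a root with $\alpha(t_j)>0$ for $j\in I$. Put $\eta_j=e^{-\alpha(t_j)}$ and $\eta=\max_{j\in I}\eta_j$. Let $m\le NR$ be a positive multiple of $N$. Then $m\eta\le1$, since $\eta\le e^{-\e L}$. With $H=\lceil R/(m\eta)\rceil$ we claim that
\begin{equation}\label{vdc}
\E\abs{\frac1H\sum_{h=1}^Hf_I(xu_\alpha(mh))}^2\ll R^{-\delta_0},
\end{equation}
where $0<\delta_0<1$ depends only on $\mathbf G$. To see this, expand the square. By \eqref{move} the term $(h,h')$ is $\E\prod_{j\in I}\Psi_j(xe^{t_j})$, where
$$\Psi_j(x)=F_j(xu_\alpha(mh\eta_j))\,F_j(xu_\alpha(mh'\eta_j)).$$
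By \eqref{sobolev} we have $S(\Psi_j)\ll R^C$. The inductive hypothesis shows that this term is $\prod_{j\in I}\int_X\Psi_j+O(R^{-1})$ if $\theta$ is small. For an index with $\eta_j=\eta$, \eqref{decay} gives $\int_X\Psi_j\ll(1+m\eta\abs{h-h'})^{-\delta_0}$. The other factors are bounded. Averaging over $h$ and $h'$ proves \eqref{vdc}.

\emph{Case 1: all $t_j$ lie in one chamber.} Some root $\alpha$, positive on this chamber, satisfies $\abs{\alpha(t_1-t_2)}\gg\Delta$. Let $\eta$ be the largest of all the $\eta_j$, and let $I=\{j\mid\eta_j\ge\eta R^{-2}\}$. This set is non-empty, and it is proper if $\theta$ is small. Take $m=N$. By \eqref{move},
$$f_{I^c}(xu_\alpha(Nh))=f_{I^c}(x)+O(R^{-1}),\qquad1\le h\le H .$$
Since $u_\alpha(Nh)$ permutes $\Omega$, \eqref{vdc} gives
$$\E f=\E\Big(f_{I^c}(x)\,\frac1H\sum_{h=1}^Hf_I(xu_\alpha(Nh))\Big)+O(R^{-1})\ll R^{-\delta_0/2}.$$

\emph{Case 2: a wall $\alpha=0$ separates the points.} The set $I=\{j\mid\alpha(t_j)>0\}$ is non-empty and proper. The group $\SL_2(\Z)$ acts through $\iota_\alpha$ on the finite set $\Omega'=\Omega\,\iota_\alpha(\SL_2(\Z))\subset X$, and this action factors through $\SL_2(\Z/D\Z)$. We give each point of $\Omega'$ the mass $1/\#\Omega$ and extend $f_I$ and $f_{I^c}$ by zero. Let $P_n$ be the projection of $L^2(\Omega')$ onto the sum of its irreducible constituents of level $n$. Then
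$$\E f=\sum_{n\mid D}\langle P_nf_I,P_nf_{I^c}\rangle .$$
We split the sum at $n_1=R^{\delta_0/4}$.

For $n\le n_1$ the range of $P_n$ is fixed by $u_\alpha(Nn)$. So $P_nf_I$ does not change when $f_I$ is replaced by the average in \eqref{vdc} with $m=Nn$. Hence $\norm{P_nf_I}\ll R^{-\delta_0/2}$, and these levels contribute $O(R^{-\delta_0/4})$.

For the remaining levels put $H_0=\lfloor e^{\e L/2}\rfloor$. As $\abs{\alpha(t_j)}\ge\e L$ for all $j$, \eqref{move} gives
$$f_I=A^+_{H_0}f_I+O(e^{-\e L/2}),\qquad f_{I^c}=A^-_{H_0}f_{I^c}+O(e^{-\e L/2})$$
in $L^2(\Omega')$. Moreover $H_0\ge D^{\e'}$ for some fixed $\e'>0$. By Lemma \ref{expansion} the operator $(A^+_{H_0})^*A^-_{H_0}$ has norm $O(n_1^{-\delta})$ on the range of $\sum_{n>n_1}P_n$. These levels therefore contribute $O(n_1^{-\delta}+e^{-\e L/2})$.

In both cases $\E f\ll e^{-\delta\Delta}$, which completes the induction.
\end{proof}

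\section{The variance for $\SL_3$}\label{secsl3}
In this section $G=\SL_3(\R)$, $K=\mathrm{SO}(3)$, $t=\diag(t_1,t_2,t_3)$ and $dt=dt_1dt_2$. A $2$-form $\omega$ on $Y$ is a $K$-equivariant map from $\bigwedge^2\mathfrak p$ to functions on $X$, where $\mathfrak p$ is the space of symmetric matrices of trace $0$. Let $\phi$ be the image of
$$\mathbf e=\diag(1,0,-1)\wedge\diag(0,1,-1).$$
Then $\modsym x\omega=\modsym x\phi$.

\begin{proposition}\label{constant}
If $\omega$ is real, cuspidal and harmonic, then $\sigma^2=6\norm\omega^2/\vol(Y)$.
\end{proposition}

\begin{proof}
The only infinite-dimensional irreducible unitary representation of $G$ with non-zero $(\mathfrak g,K)$-cohomology is the representation $\pi$ induced from the discrete series of weight $3$ on a maximal parabolic subgroup, see \cite{AGG,VZ}. Its lowest $K$-type is the $7$-dimensional space of harmonic cubics, which occurs once. The space $\bigwedge^2\mathfrak p$ is the sum of this $K$-type and a $3$-dimensional one, and $\omega$ vanishes on the latter. The vector $\mathbf e$ is fixed by the diagonal sign matrices in $K$. So it lies in the $7$-dimensional summand and corresponds to a multiple of $z_1z_2z_3$. In our metric $\abs{\mathbf e}^2=12$. By Schur's lemma,
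\begin{equation}\label{schur}
\sigma^2=\kappa\int_X\phi^2=\frac{12\kappa}7\,\frac{\norm\omega^2}{\vol(Y)},\qquad\kappa=\int_\fa\frac{\langle\pi(e^t)v,v\rangle}{\langle v,v\rangle}\,dt,
\end{equation}
where $v\in\pi$ is the vector corresponding to $z_1z_2z_3$. We must show that $\kappa=7/2$.

We realize $\pi$ on functions $f(z)$ of $z\in\C^3$, with $z$ and $\bar z$ independent, which are homogeneous of degree $-3$ and holomorphic along each complexified real plane. The action is $f(g^{-1}z)$, and the norm is the integral of the density $\abs f^2$ over $\mathbb P^2(\C)$. The restriction to one plane is the discrete series of weight $3$, on two half-planes. For a harmonic cubic $h$ put
$$f_h(z)=h(p)\,(z\cdot p)^{-3},$$
where $p\in\C z+\C\bar z$ satisfies $p\cdot p=0$ and lies in the half-plane opposite to that of $z$. The function $f_h$ is bounded on the unit sphere, and $h\mapsto f_h$ is $K$-equivariant. So we may take $v=f_{z_1z_2z_3}$.

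Up to a null set, the real planes form four free orbits of $\exp\fa$, which are permuted by the sign matrices. One orbit contains the plane $z_1+z_2+z_3=0$, which we parametrize by $z(w)=(w-1,-w,1)$. For $\Im w>0$ put $F_t(w)=(\pi(e^t)v)(z(w))$. This function lies in the Bergman space of weight $3$. We normalize that space so that its reproducing kernel is
$$k_\zeta(w)=(-i(w-\bar\zeta))^{-3}=\frac12\int_0^\infty\lambda^2e^{i\lambda(w-\bar\zeta)}\,d\lambda .$$
The four orbits contribute equally to $\langle\pi(e^s)v,v\rangle$, and the two half-planes contribute complex conjugate amounts. So this matrix coefficient is a constant multiple of $\Re\int\langle F_{t+s},F_t\rangle\,dt$, and
\begin{equation}\label{ratio}
\kappa=\norm{\int_\fa F_t\,dt}^2\Big/\int_\fa\norm{F_t}^2dt .
\end{equation}

Let $\mathcal T$ be the ideal triangle with vertices $0,1,\infty$. For $\zeta=a+ib\in\mathcal T$ put
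$$s=a(1-a),\qquad y_1=\frac ab,\quad y_2=\frac{1-a}b,\quad y_3=\frac{b^2-s}b .$$
The equations $e^{-2t_j}=y_j(y_1y_2y_3)^{-1/3}$ identify $\mathcal T$ with $\fa$, and
$$d\mu:=\frac{da\,db}{b^2}=6y_1y_2y_3\,dt .$$
We have $\sum y_jz_j(w)^2=(w-\zeta)(w-\bar\zeta)/b$ and $\sum y_jz_j(w)z_j(\bar\zeta)=-i(w-\bar\zeta)$. Since $z_1z_2z_3$ is invariant under $\exp\fa$, it follows that
$$F_t=y_1y_2y_3\,\bar\zeta(1-\bar\zeta)\,k_\zeta .$$
As $\norm{k_\zeta}^2=(2b)^{-3}$, the integrals in \eqref{ratio} converge absolutely. The denominator is
\begin{align*}
\int_\fa\norm{F_t}^2dt&=\frac1{48}\int_0^1\!\int_{\sqrt s}^\infty\frac{s(b^2-s)\big(b^4+(1-2s)b^2+s^2\big)}{b^8}\,db\,da\\
&=\frac1{48}\int_0^1\Big(\frac{16}{35}s^{1/2}+\frac2{15}s^{-1/2}\Big)da=\frac\pi{252}.
\end{align*}
For the numerator we observe that $\zeta(1-\zeta)\,d\mu=d\zeta\wedge dy_3$. The function $y_3$ vanishes on the circular side of $\mathcal T$ and equals $b$ on the two vertical sides. By Stokes' theorem,
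$$\abs{\int_{\mathcal T}\zeta(1-\zeta)e^{i\lambda\zeta}\,d\mu}=\abs{e^{i\lambda}-1}\int_0^\infty be^{-\lambda b}\,db=\frac{\abs{e^{i\lambda}-1}}{\lambda^2}.$$
The integral formula for $k_\zeta$ now gives
$$\norm{\int_\fa F_t\,dt}^2=\frac1{36}\cdot\frac12\int_0^\infty\frac{\abs{e^{i\lambda}-1}^2}{\lambda^2}\,d\lambda=\frac\pi{72}.$$
Hence $\kappa=252/72=7/2$.
\end{proof}

\section{Calculating the moments}\label{secmoments}
We now prove Theorem \ref{main} by the method of moments. The points are grouped into clusters as in \cite{BjG}. Fix a small $\e>0$ and put
$$Z_\e(x)=\int_{\Pi_\e}\phi(xe^t)\,dt,\qquad c(t)=\int_X\phi(xe^t)\phi(x)\,dx .$$
By \eqref{decay} we have $c(t)\ll e^{-\delta\abs t}$. We claim that, as $L\to\infty$,
\begin{equation}\label{moments}
\E Z_\e^k=\begin{cases}\dfrac{(2m)!}{m!\,2^m}\big(\sigma^2\vol(\Pi_\e)\big)^m+o(L^{rm}),&k=2m,\\[2mm]o(L^{rk/2}),&k\text{ odd}.\end{cases}
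\end{equation}
The left-hand side is the integral over $\Pi_\e^k$ of the bounded function
$$\Phi(t_1,\dots,t_k)=\E\prod_j\phi(xe^{t_j}).$$

Choose $C_0$ such that $c(t)\ll L^{-rk}$ for $\abs t\ge C_0\log L$. Then choose $C_1<\dots<C_k$, each sufficiently large in terms of the one before. Given $t_1,\dots,t_k$, let $\mathcal G_l$ be the graph on $\{1,\dots,k\}$ which joins $i$ and $j$ when $\abs{t_i-t_j}\le C_l\log L$. For some $l<k$ the graphs $\mathcal G_l$ and $\mathcal G_{l+1}$ have the same components. For each component $I$ choose a point $t_I$ among the $t_j$, $j\in I$, and put $F_I(x)=\prod_{j\in I}\phi(xe^{t_j-t_I})$. Then $S(F_I)\le L^{O(C_l)}$, while the points $t_I$ are more than $C_{l+1}\log L$ apart. Theorem \ref{mixing} gives
\begin{equation}\label{clusters}
\Phi(t_1,\dots,t_k)=\prod_I\int_XF_I+O(L^{-rk}).
\end{equation}
The error term contributes $O(1)$ to $\E Z_\e^k$. We distinguish three cases according to the shape of $\mathcal G_k$.

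If $\mathcal G_k$ has an isolated vertex, the product in \eqref{clusters} vanishes, because $\phi$ has mean zero.

The tuples for which $\mathcal G_k$ has fewer than $k/2$ components form a set of volume $O(L^{r(k-1)/2}\log^{rk}L)=o(L^{rk/2})$.

In the remaining case $k=2m$ and $\mathcal G_k$ is a perfect matching. Then
$$\Phi(t_1,\dots,t_k)=\prod_{\{i,j\}\in\mathcal G_k}c(t_i-t_j)+O(L^{-rk}).$$
This is \eqref{clusters} if no pair is split in $\mathcal G_l$, and otherwise both sides are $O(L^{-rk})$. For each of the $(2m)!/(m!\,2^m)$ matchings we may extend the integral of this product to all of $\Pi_\e^k$. By the choice of $C_0$ and the volume bound above, the error is $o(L^{rm})$. Finally, $\Pi_\e$ is a union of $\#W$ convex sets of diameter $O(L)$, so
$$\int_{\Pi_\e}\int_{\Pi_\e}c(t-t')\,dt\,dt'=\sigma^2\vol(\Pi_\e)+O(L^{r-1}).$$
This proves \eqref{moments}.

A Gaussian distribution is determined by its moments. So $Z_\e/\sqrt{\vol(\Pi_\e)}$ tends in distribution to the Gaussian of variance $\sigma^2$. We have $\vol(\Pi\setminus\Pi_\e)\ll\e L^r$, and Corollary \ref{variance} gives
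$$\E\abs{\modsym x\phi-Z_\e(x)}^2\ll\e L^r+L^{r-1},$$
with an implied constant independent of $\e$. Since $\vol(\Pi)\asymp L^r$, we obtain Theorem \ref{main} by letting first $L\to\infty$ and then $\e\to0$.

To deduce Theorem \ref{sl3} we take $V_i(\Z)=V_i\cap\bigwedge\mathfrak{sl}_3(\Z)$. After rescaling,
$$M(q_1,q_2)=\SL_3(\Z)\,e^{-y}\,\SL_3(\Z),\qquad\alpha_i(y)=\log q_i .$$
This is a finite union of double cosets of $\G$, and each of them has $\log d_i=\chi_i(y)$. So $\Pi$ is the convex hull of $Wy$, a hexagon or a triangle, with
$$\vol(\Pi)=\tfrac12\left(\log^2q_1+4\log q_1\log q_2+\log^2q_2\right).$$
By Proposition \ref{constant} we have $\sigma^2\vol(\Pi)=\mathcal V$, and Theorem \ref{sl3} follows from Theorem \ref{main}.

\begin{remark}
For $\SL_2$ and a harmonic $1$-form $\omega$, with $t$ the arc length, we have $c(t)=\norm\omega^2/(2\vol(Y)\cosh^2(t/2))$. Thus $\sigma^2=2\norm\omega^2/\vol(Y)$, which is the constant in \cite{PR2}. For a general cusp form $\sigma$ can vanish, for instance when $\phi$ is a derivative along $\fa$. We have not decided when this happens for harmonic forms on other groups. Our argument discards a neighbourhood of the walls, so it gives no information on the values of the symbols modulo a prime.
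\end{remark}

\end{document}
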